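# Approximate Counting for All Degrees via Bounded-Independence Sampling

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic, fully polynomial-time approximation scheme for the hard-core model up to the uniqueness threshold, with no bound on the degree. Fix $\delta>0$. Given a graph of maximum degree $\Delta$, an activity $\lambda\le(1-\delta)\lambda_c(\Delta)$, and an error parameter $\varepsilon$, our algorithm approximates the partition function to within a factor $1\pm\varepsilon$ in time $(N/\varepsilon)^{O_\delta(1)}$, where $N$ is the input length. Earlier deterministic algorithms have an exponent that grows with $\Delta$. We also obtain deterministic schemes for permanents of matrices with entries in $[\delta,1]$ and for the hard-sphere model, where the known ones take quasipolynomial time.

Our algorithm builds on the method of Doron, Murtagh, Vadhan, and Zuckerman [DMVZ20] for derandomizing spectral sparsification. We use it to sparsify each level of Weitz's recursion tree, and we recover the values at the discarded nodes by linear regression.

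## 1 Introduction

The hard-core counting problem asks, given a graph $G$ and an activity $\lambda>0$, for the partition function
$$Z_G(\lambda)=\sum_{I\text{ independent in }G}\lambda^{|I|}.$$
Exact computation is #P-hard, so one seeks a $(1\pm\varepsilon)$-approximation in time polynomial in $1/\varepsilon$ and the input length $N$. A deterministic algorithm of this kind is called an *FPTAS*. We give an FPTAS whose running time has an exponent independent of the degree of $G$. (Section 1.2 contains the precise statement.)

### 1.1 Background

On graphs of maximum degree $\Delta\ge3$, the complexity of the problem changes at the *uniqueness threshold*
$$\lambda_c(\Delta)=\frac{(\Delta-1)^{\Delta-1}}{(\Delta-2)^{\Delta}},$$
which satisfies $\Delta\lambda_c(\Delta)\to e$. Above it, approximation is impossible unless NP = RP [Sly10, SS14, GŠV16]. Below it, Weitz gave an algorithm based on correlation decay.

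**Theorem 1.1** ([Wei06]). *Fix $\delta>0$. For graphs of maximum degree $\Delta\ge3$ and $0<\lambda\le(1-\delta)\lambda_c(\Delta)$, one can deterministically approximate $Z_G(\lambda)$ to within $1\pm\varepsilon$ in time $(N/\varepsilon)^{O_\delta(\log\Delta)}$.*

This bound is polynomial only for bounded $\Delta$. Barvinok's interpolation method [Bar16] gives a second route: if $Z_G$ has no complex zeros near $[0,\lambda]$, then logarithmically many Taylor coefficients of $\log Z_G$ determine the answer. Peters and Regts [PeR19] proved the required zero-freeness. Patel and Regts [PaR17] compute $k$ coefficients in time $\mathrm{poly}(n)\Delta^{O(k)}$, which again puts $\Delta$ in the exponent.

Randomized algorithms have no such dependence. Glauber dynamics mixes in polynomial time for all degrees [ALO20], and in fact in nearly linear time [CE22, CFYZ22]. Recent derandomizations of Markov chain methods [FGWWY23, CFGZZ25] still need bounded degree. Li, Lu, and Yin [LLY13] handle unbounded degree for two-spin systems that have uniqueness at every degree, a condition the hard-core model does not satisfy. To our knowledge, an FPTAS for all degrees was open even at $\lambda=c/\Delta$ for an arbitrarily small constant $c>0$.

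### 1.2 Our Main Result

**Theorem 1.2.** *For every $\delta>0$ there is a deterministic algorithm that, given a graph $G$ of maximum degree $\Delta\ge3$, a rational $0<\lambda\le(1-\delta)\lambda_c(\Delta)$, and $0<\varepsilon<1$, approximates $Z_G(\lambda)$ to within $1\pm\varepsilon$. It runs in time $(N/\varepsilon)^{C}$, where $C$ depends only on $\delta$.*

The theorem follows from a result about Taylor coefficients. Give each vertex a rational weight $\lambda_v$, of either sign. The *load* of the weights is $\max_v\sum_{u\in N[v]}|\lambda_u|$, where $N[v]$ is the closed neighborhood of $v$. Define $b_1,b_2,\dots$ by
$$\log\sum_{I\text{ independent}}z^{|I|}\prod_{v\in I}\lambda_v=\sum_{t\ge1}b_tz^t .$$

**Theorem 1.3** (see also Theorem 4.1). *If the load is at most an integer $C\ge1$, then $b_1,\dots,b_k$ can be computed deterministically to additive error $\varepsilon$ in time $\mathrm{poly}(N,(8C)^k,1/\varepsilon)$.*

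The closest earlier result is the algorithm of [PaR17], which is exact and takes time $\mathrm{poly}(n)\Delta^{O(k)}$. Some error appears unavoidable once $\Delta$ is removed. The exact coefficients determine the number of independent sets of size $k$, and counting those is #W[1]-hard [FG04].

### 1.3 Techniques

Weitz's algorithm evaluates a recursion whose nodes are pairs $(v,S)$, consisting of a vertex and a set of surviving vertices. The recursion has logarithmic depth and branching about $\Delta$. We keep only polynomially many nodes at each level. The difficulty is to choose them deterministically without knowing their values.

The method comes from Doron, Murtagh, Vadhan, and Zuckerman [DMVZ20]. They sparsify a graph Laplacian, which is a sum of rank-one matrices, following [SS08]. Their analysis uses only one trace moment, so sampling with bounded independence suffices. They then try every seed and recognize a good sample by a trace test.

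To apply this, we attach a *feature vector* $\varphi(x)$ to each node $x$, with three properties:

1. The value of $x$ is a linear function of $\varphi(x)$. We cannot compute this function, but it has small norm.
2. $\|\varphi(x)\|^2\le2$.
3. The inner products $\langle\varphi(x),\varphi(x')\rangle$ are computable in polynomial time, although the dimension is superpolynomial.

The vectors come from a tree generating function that dominates the recursion term by term. Such domination is classical in the theory of cluster expansions [Pen67, ScS05]. The new observation is that evaluating the dominating function on $S\cap S'$ gives the inner product we need.

We then sparsify the sum of the matrices $\varphi(x)\varphi(x)^\top$ over each level. In [DMVZ20], the size of the sparsifier pays a power of the dimension. We need only additive error, and property 2 then removes the dimension entirely, even with pairwise independence. Property 3 makes the trace test efficient.

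**Recovering the values.** Given approximate values at the retained nodes of a level, we fit a linear function to them by ridge regression and evaluate it at the discarded nodes. The spectral guarantee keeps the error small, and the recursion then gives values one level up. This backward pass is a form of fitted value iteration [MS08]. The connection between spectral approximation and kernel ridge regression is well known [AM15], as is deterministic sample selection using a kernel [CWS10].

### 1.4 Further Applications

The permanent of a nonnegative matrix has a randomized approximation scheme [JSV04]. In deterministic polynomial time, recent work achieves factors $(1+\varepsilon)^n$ [DJ26] and $e^{o(n)}$ [KLM26]. For entries in $[\delta,1]$, Barvinok [Bar17] achieves $1\pm\varepsilon$ in time $n^{O_\delta(\log(n/\varepsilon))}$. There is also an asymptotic formula [McC14], but its error cannot be prescribed.

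**Theorem 1.4.** *For every fixed $\delta>0$, there is an FPTAS for the permanent of rational matrices with entries in $[\delta,1]$.*

The hard-sphere partition function in dimension $d$ is
$$Z_{\mathrm{HS}}=\sum_{t\ge0}\frac{\lambda^t}{t!}\,\mathrm{vol}\big\{x\in([0,L]^d)^t:\ \|x_i-x_j\|\ge1\text{ for all }i\ne j\big\}.$$
Let $v_d$ be the volume of the unit ball. For $\lambda<e/v_d$, the known deterministic algorithms take quasipolynomial time [FGKKP22, JMR24].

**Theorem 1.5.** *Fix $d$ and $\delta>0$. For an integer $L\ge1$ and a rational $0<\lambda\le(1-\delta)e/v_d$, one can deterministically approximate $Z_{\mathrm{HS}}$ to within $1\pm\varepsilon$ in time $\mathrm{poly}(N,L,1/\varepsilon)$.*

### 1.5 Open Problems

Our exponents are large and grow as $\delta\to0$. Can Theorem 1.2 hold with an absolute constant in the exponent, as it does for randomized algorithms? Our method also does not give an FPTAS for matchings at constant activity on general graphs, or for general permanents. In those cases logarithmically many coefficients are not known to suffice.

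## 2 Preliminaries

Throughout, $G$ has vertex set $V=[n]$, and $\log$ is the natural logarithm unless a base is given.

### 2.1 Matrices and Power Series

For symmetric matrices, $A\preceq B$ means that $B-A$ is positive semidefinite. The Frobenius norm is $\|A\|_F=\mathrm{Tr}(AA^\top)^{1/2}$. If $A$ and $B$ are symmetric and $\|A-B\|_F\le\eta$, then $A\preceq B+\eta I$.

We write $f_t$ or $[z^t]f$ for a coefficient of a power series $f$. We identify a series modulo $z^k$ with its coefficient vector in $\mathbb R^k$. Products satisfy $\|fg\|_1\le\|f\|_1\|g\|_1$ and $\|fg\|_2\le\|f\|_1\|g\|_2$.

### 2.2 The Independence Polynomial

For $S\subseteq V$, let $Z_S=\sum_I z^{|I|}\prod_{v\in I}\lambda_v$, summed over the independent sets $I\subseteq S$. A *state* is a pair $x=(v,S)$ with $v\in V$ and $S\subseteq V$. Its *value* is the formal power series
$$q(x)=\mathbf 1[v\in S]\cdot Z_{S\setminus N[v]}/Z_S .$$
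For each $u\in N[v]$, the state $x$ has a *child*
$$x^u=\big(u,\ S\setminus\{w\in N[v]:w<u\}\big).$$
The next lemma is a form of the standard recursion [ScS05, Wei06].

**Lemma 2.1.** *For every state $x=(v,S)$ and every $t\ge1$,*
$$q(x)=\mathbf 1[v\in S]\prod_{u\in N[v]}\big(1-z\lambda_u\,q(x^u)\big),\qquad t\,b_t=\sum_{v\in V}\lambda_v\,q_{t-1}(v,V).$$

*Proof.* For every $u$ and $T$ we have $Z_{T\setminus\{u\}}/Z_T=1-z\lambda_uq(u,T)$. Deleting the vertices of $N[v]$ from $S$ in increasing order gives the first identity. The second follows from $Z_V'=\sum_v\lambda_vZ_{V\setminus N[v]}$. ∎

### 2.3 Bounded-Independence Sampling

We use the standard pairwise independent sample space. Let $\ell\le M$ be powers of two, and identify $[M]$ with the field of size $M$. Choose field elements $\alpha,\beta$ uniformly, and let $r_i\in[\ell]$ be given by the first $\log_2\ell$ bits of $\alpha i+\beta$. Then $r_1,\dots,r_M$ are uniform and pairwise independent, and there are $M^2$ seeds.

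### 2.4 Auxiliary Claims

The following claims are proved in Appendix A. The first is Barvinok's interpolation method [Bar16], stated for approximate coefficients.

**Claim 2.2.** *Fix $\kappa>0$. Let $P$ be a real polynomial of degree at most $n$, with $P(0)=1$ and no complex zeros within distance $\kappa$ of $[0,1]$. Let $0<\varepsilon<1/2$. There is a $k=O_\kappa(\log(n/\varepsilon))$ such that, given the first $k$ Taylor coefficients of $\log P$ to additive error $\varepsilon\,2^{-O_\kappa(k)}$, one can compute $\log P(1)$ to additive error $\varepsilon$ in polynomial time.*

The second gives a zero-free region whose width does not depend on $\Delta$. Its proof adapts the contraction argument that Michelen and Perkins [MP23] use for continuous gases.

**Claim 2.3.** *For every $0<\delta<1$ there are $\kappa>0$ and $\Delta_0$ with the following property. If $\Delta\ge\Delta_0$, all degrees of $G$ are at most $\Delta$, and $0<\lambda\le(1-\delta)e/\Delta$, then $Z_G(z\lambda)\ne0$ for every $z$ within distance $\kappa$ of $[0,1]$.*

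## 3 Sparsifying the Recursion via Bounded-Independence Sampling

In this section the load is at most $1/8$. We fix $k$ and view values as vectors in $\mathbb R^k$.

### 3.1 Feature Vectors

**Lemma 3.1.** *There are vectors $\varphi(x)$, in a finite-dimensional real space, and a matrix $\Theta^*$ such that for all states $x,x'$:*

1. *$\Theta^*\varphi(x)=q(x)$.*
2. *$\|\varphi(x)\|_2^2\le2$, $\ \|\Theta^*\|_F^2\le2n$, and $|q_t(x)|\le2^{1-t}$.*
3. *$K(x,x')=\langle\varphi(x),\varphi(x')\rangle$ is rational and can be computed exactly in time $\mathrm{poly}(N,k)$.*

*Proof.* Let $s=(s_1,\dots,s_n)$ be variables. Let $s^{v,u}$ be $s$ with $s_w$ set to zero for every $w\in N[v]$ with $w<u$. Define power series in $z$, whose coefficients are polynomials in $s$, by
$$A_v(s)=s_v\prod_{u\in N[v]}\big(1-z\lambda_uA_u(s^{v,u})\big),\qquad B_v(s)=s_v\prod_{u\in N[v]}\big(1+z|\lambda_u|B_u(s)\big).$$
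The coefficient of $z^t$ on each right side involves only coefficients of lower order, so these equations have unique solutions. Write $\mathbf 1_S$ for the indicator vector of $S$. Lemma 2.1 and induction on the order give $q(v,S)=A_v(\mathbf 1_S)$.

For a monomial $m$ in $s$, let $A_{v,t,m}$ and $B_{v,t,m}$ be the coefficients of $z^tm$. Then
$$|A_{v,t,m}|\le B_{v,t,m}. \tag{1}$$
This follows by induction on $t$. Coefficientwise domination is preserved by sums and products, and by setting variables of the dominated polynomial to zero.

Next let $\beta_T=\max_v\sum_{t\le T}2^t\sum_mB_{v,t,m}$. We have $\beta_0=1$, and the load bound gives
$$\beta_T\le\max_v\prod_{u\in N[v]}(1+2|\lambda_u|\beta_{T-1})\le e^{\beta_{T-1}/4}.$$
By induction,
$$\beta_T\le2\quad\text{for all }T. \tag{2}$$
Together, (1) and (2) give $|q_t(x)|\le2^{1-t}$.

Set $w_{v,m}=\sum_{t<k}B_{v,t,m}$, so that $\sum_mw_{v,m}\le2$ by (2). The coordinates of our space are the pairs $(v,m)$ with $w_{v,m}>0$. Define
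$$\varphi(v,S)_{(v',m)}=\mathbf 1[v=v']\,\sqrt{w_{v,m}}\;m(\mathbf 1_S),\qquad \Theta^*_{t,(v,m)}=\frac{A_{v,t,m}}{\sqrt{w_{v,m}}}\quad(0\le t<k).$$
By (1), $w_{v,m}=0$ implies $A_{v,t,m}=0$ for all $t<k$, so item 1 holds. Also $\|\varphi(v,S)\|_2^2\le\sum_mw_{v,m}\le2$, and
$$\|\Theta^*\|_F^2\le\sum_{v,m}\frac{\sum_{t<k}B_{v,t,m}^2}{w_{v,m}}\le\sum_{v,m}w_{v,m}\le2n .$$

Finally, every monomial satisfies $m(\mathbf 1_S)\,m(\mathbf 1_{S'})=m(\mathbf 1_{S\cap S'})$. Hence
$$K\big((v,S),(v',S')\big)=\mathbf 1[v=v']\sum_{t<k}[z^t]B_v(\mathbf 1_{S\cap S'}).$$
The equation for $B$ uses the same argument $s$ on both sides. After substituting $s=\mathbf 1_{S\cap S'}$, we can therefore compute the coefficients for all $n$ vertices, one order at a time. If $a$ is a common denominator of the weights, each coefficient of order $t$ is at most 2 and has denominator dividing $a^t$. All numbers thus have polynomial length. ∎

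### 3.2 Sampling and Testing

For a list $\mathcal P$ of states, possibly with repetitions, and a vector-valued function $f$, define
$$\Sigma_{\mathcal P}=\frac1{|\mathcal P|}\sum_{x\in\mathcal P}\varphi(x)\varphi(x)^\top,\qquad \|f\|_{\mathcal P}^2=\frac1{|\mathcal P|}\sum_{x\in\mathcal P}\|f(x)\|_2^2 .$$

Let $\ell$ be the power of two with $2n\le\ell<4n$. The *child list* $\mathcal L(x)$ of $x=(v,S)$ contains $\lceil4\ell|\lambda_u|\rceil$ copies of $x^u$ for each $u\in N[v]$. This makes at most $\ell/2+n\le\ell$ entries, and we pad the list to length $\ell$ with copies of $x$. For every nonnegative function $g$,
$$\sum_{u\in N[v]}|\lambda_u|\,g(x^u)\le\frac1{4\ell}\sum_{x'\in\mathcal L(x)}g(x'). \tag{3}$$
Let $\mathcal C(\mathcal P)$ be the concatenation of the lists $\mathcal L(x)$ over $x\in\mathcal P$.

**Theorem 3.2** (sparsifying one level). *Let $\eta>0$ be rational, and let $M\ge\max\{\ell,4/\eta^2\}$ be a power of two. Given a list $\mathcal P$ of $M$ states, one can deterministically find, in polynomial time in $M$, $k$, and the input length, a list $\mathcal P'$ of $M$ states with*
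$$\Sigma_{\mathcal C(\mathcal P)}\preceq\Sigma_{\mathcal P'}+\eta I .$$

*Proof.* Let $\mathcal P=(x_1,\dots,x_M)$. Draw $r_1,\dots,r_M$ as in Section 2.3, and let $x_i'$ be entry $r_i$ of $\mathcal L(x_i)$. Put $\mathcal P'=(x_1',\dots,x_M')$ and $X_i=\varphi(x_i')\varphi(x_i')^\top$. Then
$$E:=\Sigma_{\mathcal P'}-\Sigma_{\mathcal C(\mathcal P)}=\frac1M\sum_i(X_i-\mathbb EX_i).$$
Pairwise independence makes the cross terms of $\mathrm{Tr}(E^2)$ vanish in expectation. Therefore
$$\mathbb E\,\mathrm{Tr}(E^2)\le\frac1{M^2}\sum_i\mathbb E\|\varphi(x_i')\|_2^4\le\frac4M\le\eta^2 ,$$
and some seed has $\mathrm{Tr}(E^2)\le\eta^2$.

For any fixed seed, $E=\sum_xc_x\varphi(x)\varphi(x)^\top$, where $x$ ranges over at most $M\ell$ states and the $c_x$ are known rationals. Consequently
$$\mathrm{Tr}(E^2)=\sum_{x,x'}c_xc_{x'}K(x,x')^2,$$
which we can compute exactly by Lemma 3.1. We try all $M^2$ seeds and return the first list with $\mathrm{Tr}(E^2)\le\eta^2$. ∎

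### 3.3 Recovering Values From a Sparsifier

**Lemma 3.3.** *Suppose $\mathcal P=(x_1,\dots,x_M)$ and $\Sigma_{\mathcal C}\preceq\Sigma_{\mathcal P}+\eta I$. Given rational vectors $y(x_i)\in\mathbb R^k$, one can evaluate in polynomial time, at any state, a function $f$ satisfying*
$$\|f-q\|_{\mathcal C}\le\|y-q\|_{\mathcal P}+\sqrt{2n\eta}.$$

*Proof.* Let $\hat\Theta$ minimize $\|\Theta\varphi-y\|_{\mathcal P}^2+\eta\|\Theta\|_F^2$, and set $f=\hat\Theta\varphi$. Let $Y$ be the matrix with columns $y(x_i)$, and let $\mathbf K=(K(x_i,x_j))_{i,j}$. The normal equations give
$$f(x)=Y(\mathbf K+\eta MI)^{-1}\big(K(x_i,x)\big)_{i\in[M]},$$
which can be computed exactly in polynomial time.

For the error bound, consider the linear map
$$\iota(\Theta)=\Big(\big(\Theta\varphi(x_i)/\sqrt M\big)_i,\ \sqrt\eta\,\Theta\Big)$$
and the point $p=\big((y(x_i)/\sqrt M)_i,\,0\big)$. By definition, $\iota(\hat\Theta)$ is the orthogonal projection of $p$ onto the image of $\iota$. With $W=\hat\Theta-\Theta^*$, it follows that
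$$\|\iota(W)\|^2\le\|p-\iota(\Theta^*)\|^2=\|y-q\|_{\mathcal P}^2+\eta\|\Theta^*\|_F^2\le\|y-q\|_{\mathcal P}^2+2n\eta .$$
The spectral hypothesis now gives
$$\|f-q\|_{\mathcal C}^2=\mathrm{Tr}(W\Sigma_{\mathcal C}W^\top)\le\mathrm{Tr}\big(W(\Sigma_{\mathcal P}+\eta I)W^\top\big)=\|\iota(W)\|^2 .\qquad∎$$

## 4 Taylor Coefficients in Deterministic Polynomial Time

**Theorem 4.1.** *If the load is at most $1/8$ and $0<\varepsilon<1$, the algorithm of Figure 1 computes $b_1,\dots,b_k$ to additive error $\varepsilon$ in time $\mathrm{poly}(N,k,1/\varepsilon)$.*

> **Coefficients**$(G,(\lambda_v),k,\varepsilon)$
>
> 1. Set $D=\lceil\log_2(2n^4/\varepsilon^2)\rceil$, $\eta=2^{-D}$, and $M=4/\eta^2$. Let $\mathcal P_0$ be a list of $M$ states that cycles through $(1,V),\dots,(n,V)$.
> 2. For $j=0,\dots,D-1$, obtain $\mathcal P_{j+1}$ from $\mathcal P_j$ by Theorem 3.2.
> 3. Set $y_D=0$ on $\mathcal P_D$.
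> 4. For $j=D-1,\dots,0$:
>    - Apply Lemma 3.3 to $y_{j+1}$ on $\mathcal P_{j+1}$, obtaining $f$.
>    - Obtain $\bar f$ by clipping each coefficient $f_t$ to $[-2^{1-t},2^{1-t}]$.
>    - For each $x=(v,S)\in\mathcal P_j$, compute $\mathbf 1[v\in S]\prod_{u\in N[v]}(1-z\lambda_u\bar f(x^u))$ modulo $z^k$. Round each coefficient to the nearest multiple of $\eta/k$, and call the result $y_j(x)$.
> 5. For $t=1,\dots,k$, output $\frac1t\sum_v\lambda_v\,[z^{t-1}]\,y_0(v,V)$.

*Figure 1: Computing Taylor coefficients from a sparsified recursion.*

*Proof.* The number $M=O(n^8/\varepsilon^4)$ is a power of two and exceeds $\ell$, so Theorem 3.2 applies. Rounding keeps each coefficient of $y_j$ to $O(\log(k/\eta))$ bits. The running time is therefore polynomial.

Let $e_j=\|y_j-q\|_{\mathcal P_j}$. By Lemma 3.1 we have $\|q(x)\|_1\le4$, so $e_D\le4$. Fix $j<D$. The true coefficients lie in the clipping intervals, so clipping cannot increase the error. Theorem 3.2 and Lemma 3.3 then give
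$$\|\bar f-q\|_{\mathcal C(\mathcal P_j)}\le e_{j+1}+\sqrt{2n\eta}. \tag{4}$$

Fix $x\in\mathcal P_j$. We compare the product in Step 4 with the product in Lemma 2.1, changing one factor at a time. In both products, the factor for $u$ has $\ell_1$-norm at most $1+4|\lambda_u|$. Any product of such factors, over distinct $u\in N[v]$, has $\ell_1$-norm at most $e^{1/2}<2$. Including the rounding error, we get
$$\|y_j(x)-q(x)\|_2\le\eta+2\sum_{u\in N[v]}|\lambda_u|\,\|\bar f(x^u)-q(x^u)\|_2\le\eta+\tfrac12\|\bar f-q\|_{\mathcal L(x)},$$
where the second inequality uses (3) and Cauchy–Schwarz.

Take the root mean square over $x\in\mathcal P_j$ and apply (4):
$$e_j\le\eta+\tfrac12\big(e_{j+1}+\sqrt{2n\eta}\big)\le\tfrac12e_{j+1}+2\sqrt{n\eta}.$$
Hence $e_0\le4\cdot2^{-D}+4\sqrt{n\eta}\le8\sqrt{n\eta}$.

Each state $(v,V)$ fills at least a $1/(2n)$ fraction of $\mathcal P_0$, so $\|y_0(v,V)-q(v,V)\|_2\le\sqrt{2n}\,e_0$. By Lemma 2.1, each output has error at most
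$$\frac n8\cdot\sqrt{2n}\cdot8\sqrt{n\eta}=n^2\sqrt{2\eta}\le\varepsilon .\qquad∎$$

*Proof of Theorem 1.3.* Dividing the weights by $8C$ divides $b_t$ by $(8C)^t$. Apply Theorem 4.1 to the scaled weights with error $\varepsilon(8C)^{-k}$. ∎

## 5 Approximating Partition Functions

### 5.1 Completing the Proof of Theorem 1.2

**Lemma 5.1.** *For every $0<\delta<1$ there is a $\Delta_0$ and an FPTAS for $Z_G(\lambda)$ on all inputs $(G,\Delta,\lambda)$ such that $\Delta\ge\Delta_0$, all degrees are at most $\Delta$, and $0<\lambda\le(1-\delta)e/\Delta$.*

*Proof.* By Claim 2.3, the polynomial $P(z)=Z_G(z\lambda)$ satisfies the hypothesis of Claim 2.2, with $\kappa$ depending only on $\delta$. We therefore need $k=O_\delta(\log(n/\varepsilon))$ coefficients of $\log P$, each to error $(\varepsilon/n)^{O_\delta(1)}$. The load is at most $(\Delta+1)\lambda<6$, so Theorem 1.3 supplies them in time $(N/\varepsilon)^{O_\delta(1)}$. ∎

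*Proof of Theorem 1.2.* Since $\Delta\lambda_c(\Delta)\to e$, we have $(1-\delta)\lambda_c(\Delta)\le(1-\delta/2)e/\Delta$ for all large $\Delta$. Lemma 5.1 thus covers every $\Delta$ above a constant that depends only on $\delta$. Theorem 1.1 covers the remaining degrees, with an exponent that depends only on $\delta$. ∎

### 5.2 Permanents

We use the following zero-free region.

**Theorem 5.2** ([Bar17]). *For every $0\le\theta<1$ there is a $\tau>0$ such that $\mathrm{per}\,X\ne0$ for every complex square matrix $X$ whose entries satisfy $|1-\mathrm{Re}\,X_{ij}|\le\theta$ and $|\mathrm{Im}\,X_{ij}|\le\tau$.*

*Proof of Theorem 1.4.* Let $A$ be the $n\times n$ input and $J$ the all-ones matrix. Set $P(z)=\mathrm{per}(J+z(A-J))/n!$. Theorem 5.2 with $\theta=1-\delta/2$ shows that $P$ has no zeros within distance $\min\{\delta/2,\tau\}$ of $[0,1]$. By Claim 2.2, it suffices to approximate $k=O_\delta(\log(n/\varepsilon))$ coefficients of $\log P$ to error $(\varepsilon/n)^{O_\delta(1)}$. If $n<8k$, we instead compute the permanent exactly by Ryser's formula, in time $2^n\mathrm{poly}(N)$. So assume $n\ge8k$.

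Give the vertices of the line graph of $K_{n,n}$ the weights $(A_{ij}-1)/n$. The load is at most 2, so Theorem 1.3 approximates the corresponding $b_1,\dots,b_k$. Lemmas 2.1 and 3.1, applied to these weights divided by 16, give $j|b_j|\le n8^j/4$. Expanding the permanent over partial matchings yields
$$[z^t]P=\frac{n^t(n-t)!}{n!}\,[z^t]\exp\Big(\sum_jb_jz^j\Big). \tag{5}$$
We substitute the approximate $b_j$ into (5) and take the formal logarithm. The next claim bounds the resulting error.

**Claim 5.3.** *View $[z^t]\log P$, for $t\le k$, as a polynomial in $b_1,\dots,b_k$ through (5). On the region where $j|b_j|\le n8^j$ for all $j$, its partial derivatives are at most $160^t$ in absolute value.*

*Proof.* Work modulo $z^{k+1}$. For $0\le m\le3k$ and $t\le k$, define
$$c^{(m)}_t=\prod_{i=0}^{t-1}\Big(1-\frac{m+i}n\Big)^{-1}\le2^t,\qquad F_m=\sum_{t\le k}c_t^{(m)}z^t\,[z^t]\exp\Big(\sum_jb_jz^j\Big).$$
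Then $F_0=P$. Since $c_t^{(m)}=c_j^{(m)}c_{t-j}^{(m+j)}$, for $m\le2k$ we have
$$\frac{\partial F_m}{\partial b_j}=c_j^{(m)}z^jF_{m+j},\qquad zF_m'=\sum_jjb_jc_j^{(m)}z^jF_{m+j}.$$
Since $c_t^{(m)}=c_t^{(m+1)}\big(1-\frac t{n-m}\big)$, we also have $F_m=F_{m+1}-zF_{m+1}'/(n-m)$. The ratios $R_m=F_{m+1}/F_m$ therefore satisfy, for $m<k$,
$$R_m=\Big(1-\frac1{n-m}\sum_jjb_jc_j^{(m+1)}z^jR_{m+1}\cdots R_{m+j}\Big)^{-1}.$$

Let $|f|_T=\sum_{t\le T}|f_t|160^{-t}$, which is submultiplicative. We show $|R_m|_{k-m}\le2$ by downward induction on $m$. For $m=k$, only the constant term 1 contributes. For $m<k$, the terms of order at most $k-m$ involve $R_{m+i}$ only up to order $k-m-i$. The subtracted series thus has $|\cdot|_{k-m}$ at most
$$2\sum_{j\ge1}\Big(\frac{8\cdot2\cdot2}{160}\Big)^j=\frac12,$$
and so $|R_m|_{k-m}\le2$.

Finally, $\partial\log F_0/\partial b_j=c_j^{(0)}z^jR_0\cdots R_{j-1}$. This series has $|\cdot|_k\le(4/160)^j\le1$, which proves the claim. ∎

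An error $\xi\le1$ in each $b_j$ keeps us inside the region of Claim 5.3. It changes each required coefficient of $\log P$ by at most $k\,160^k\xi$. So $\xi=(\varepsilon/n)^{O_\delta(1)}$ suffices, and the total time is polynomial. ∎

### 5.3 Hard Spheres

*Proof of Theorem 1.5.* We discretize, as in [FGKKP22]. Divide $[0,L]^d$ into cubes of side $h$, where $1/h$ is an integer. Put $\xi=h\sqrt d<1$ and $\mu=\lambda h^d$. Let $G^-$ and $G^+$ be the graphs on the cube centers that join two centers at distance less than $1-\xi$ and $1+\xi$, respectively. Moving points to their cube centers changes distances by at most $\xi$, so
$$Z_{G^+}(\mu)\le Z_{\mathrm{HS}}\le Z_{G^-}(\mu).$$

Under the hard-core distribution on $G^-$, any two given vertices are both occupied with probability at most $\mu^2$. The graph $G^+$ has $O_d(L^d\xi/h^{2d})$ more edges than $G^-$. A union bound gives
$$Z_{G^+}(\mu)/Z_{G^-}(\mu)\ge1-O_d(\lambda^2L^d\xi).$$

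The cubes of the neighbors of a vertex in $G^-$ lie inside a unit ball, so all degrees are at most $\Delta=\lceil v_d/h^d\rceil$. Take $h=\Theta_{d,\delta}(\varepsilon/L^d)$ with a small enough constant. Then the ratio above is at least $1-\varepsilon/3$, the bound $\Delta$ is as large as Lemma 5.1 requires, and $\Delta\mu\le(1-\delta/2)e$. Apply that lemma to $G^-$, which has $\mathrm{poly}(L/\varepsilon)$ vertices, with error $\varepsilon/3$. ∎

## References

- [ALO20] N. Anari, K. Liu, S. Oveis Gharan. Spectral independence in high-dimensional expanders and applications to the hardcore model. FOCS 2020.
- [AM15] A. El Alaoui, M. Mahoney. Fast randomized kernel ridge regression with statistical guarantees. NeurIPS 2015.
- [Bar16] A. Barvinok. *Combinatorics and Complexity of Partition Functions*. Springer, 2016.
- [Bar17] A. Barvinok. Approximating permanents and hafnians. *Discrete Analysis*, 2017.
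- [CE22] Y. Chen, R. Eldan. Localization schemes: a framework for proving mixing bounds for Markov chains. FOCS 2022.
- [CFGZZ25] X. Chen, W. Feng, H. Guo, X. Zhang, Z. Zou. Deterministic counting from coupling independence. FOCS 2025.
- [CFYZ22] X. Chen, W. Feng, Y. Yin, X. Zhang. Optimal mixing for two-state anti-ferromagnetic spin systems. FOCS 2022.
- [CWS10] Y. Chen, M. Welling, A. Smola. Super-samples from kernel herding. UAI 2010.
- [DJ26] D. Dong, V. Jain. A deterministic $(1+\varepsilon)^n$ approximation for the permanent of a nonnegative matrix. arXiv:2609.11049.
- [DMVZ20] D. Doron, J. Murtagh, S. Vadhan, D. Zuckerman. Spectral sparsification via bounded-independence sampling. ICALP 2020.
- [FG04] J. Flum, M. Grohe. The parameterized complexity of counting problems. *SIAM J. Comput.*, 2004.
- [FGKKP22] T. Friedrich, A. Göbel, M. Katzmann, M. Krejca, M. Pappik. Algorithms for hard-constraint point processes via discretization. COCOON 2022.
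- [FGWWY23] W. Feng, H. Guo, C. Wang, J. Wang, Y. Yin. Towards derandomising Markov chain Monte Carlo. FOCS 2023.
- [GŠV16] A. Galanis, D. Štefankovič, E. Vigoda. Inapproximability of the partition function for the antiferromagnetic Ising and hard-core models. *Combin. Probab. Comput.*, 2016.
- [JMR24] M. Jenssen, M. Michelen, M. Ravichandran. Quasipolynomial-time algorithms for Gibbs point processes. *Combin. Probab. Comput.*, 2024.
- [JSV04] M. Jerrum, A. Sinclair, E. Vigoda. A polynomial-time approximation algorithm for the permanent of a matrix with nonnegative entries. *J. ACM*, 2004.
- [KLM26] S. Kudria, J. Luo, M. Majid. Subexponential approximation of the permanent in deterministic polynomial time. arXiv:2609.10516.
- [LLY13] L. Li, P. Lu, Y. Yin. Correlation decay up to uniqueness in spin systems. SODA 2013.
- [McC14] P. McCullagh. An asymptotic approximation for the permanent of a doubly stochastic matrix. *J. Stat. Comput. Simul.*, 2014.
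- [MP23] M. Michelen, W. Perkins. Analyticity for classical gasses via recursion. *Comm. Math. Phys.*, 2023.
- [MS08] R. Munos, C. Szepesvári. Finite-time bounds for fitted value iteration. *JMLR*, 2008.
- [PaR17] V. Patel, G. Regts. Deterministic polynomial-time approximation algorithms for partition functions and graph polynomials. *SIAM J. Comput.*, 2017.
- [Pen67] O. Penrose. Convergence of fugacity expansions for classical systems. In *Statistical Mechanics: Foundations and Applications*, 1967.
- [PeR19] H. Peters, G. Regts. On a conjecture of Sokal concerning roots of the independence polynomial. *Michigan Math. J.*, 2019.
- [ScS05] A. Scott, A. Sokal. The repulsive lattice gas, the independent-set polynomial, and the Lovász local lemma. *J. Stat. Phys.*, 2005.
- [Sly10] A. Sly. Computational transition at the uniqueness threshold. FOCS 2010.
- [SS08] D. Spielman, N. Srivastava. Graph sparsification by effective resistances. STOC 2008.
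- [SS14] A. Sly, N. Sun. Counting in two-spin models on $d$-regular graphs. *Ann. Probab.*, 2014.
- [Wei06] D. Weitz. Counting independent sets up to the tree threshold. STOC 2006.

## A Deferred Proofs

*Proof of Claim 2.2.* By [Bar16, Lemma 2.2.3], there are $\rho>1$ and a real polynomial $\psi$, both depending only on $\kappa$, such that $\psi(0)=0$, $\psi(1)=1$, and $\psi$ maps the disc $|z|\le\rho$ to within distance $\kappa/2$ of $[0,1]$. Perturb the coefficients to be rational, preserving $\psi(0)$ and $\psi(1)$, so that the image stays within distance $\kappa$.

The polynomial $P\circ\psi$ has at most $n\deg\psi$ roots $\zeta_i$, all of modulus greater than $\rho$. Since $\log(P\circ\psi)=\sum_i\log(1-z/\zeta_i)$, its coefficient of order $t$ is at most $n\rho^{-t}\deg\psi$ in absolute value. So for a suitable $k=O_\kappa(\log(n/\varepsilon))$, its first $k$ coefficients sum to within $\varepsilon/2$ of $\log P(1)$.

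This sum equals $\sum_{j\le k}([z^j]\log P)\sum_{t\le k}[z^t]\psi^j$. An error $\xi$ in each coefficient of $\log P$ changes it by at most $\xi k\|\psi\|_1^k$. ∎

*Proof of Claim 2.3.* Let $\theta>0$ be small in terms of $\delta$, and set $\kappa=\theta^2$ and $\Delta_0=\lceil\theta^{-2}\rceil$. Put $\Lambda=\Delta\lambda\le(1-\delta)e$. Fix $z_0\in[0,1]$ and $z$ with $|z-z_0|\le\theta^2$, and evaluate every $Z_S$ at $z$ with all weights equal to $\lambda$. All $O(\cdot)$ constants below are absolute.

We prove by induction on $|S|$ that $Z_S\ne0$, and that for each $v\in S$,
$$Z_{S\setminus N[v]}/Z_{S\setminus\{v\}}=w^2\quad\text{for some }w\text{ within distance }\theta\text{ of }[0,1].$$
The empty set is immediate. For nonempty $S$, the second assertion implies the first, because $Z_S/Z_{S\setminus\{v\}}=1+z\lambda w^2$ and $|z\lambda w^2|=O(\theta^2)$.

To prove the second assertion, delete the neighbors $u$ of $v$ from $S\setminus\{v\}$ one at a time. The inductive hypothesis gives
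$$Z_{S\setminus N[v]}/Z_{S\setminus\{v\}}=\prod_u(1+z\lambda w_u^2)^{-1},$$
where there are at most $\Delta$ factors and $|w_u-a_u|\le\theta$ for some $a_u\in[0,1]$. Define
$$w=\exp\Big(-\tfrac12\sum_u\log(1+z\lambda w_u^2)\Big),\qquad m=z_0\lambda\sum_ua_u^2 ,$$
using the principal logarithm. Since $\lambda=O(\theta^2)$ and $\Delta\lambda\le e$,
$$\tfrac12\sum_u\log(1+z\lambda w_u^2)=\frac m2+z_0\lambda\sum_ua_u(w_u-a_u)+O(\theta^2).$$
By Cauchy–Schwarz, the middle term has modulus at most $\theta\sqrt{\Lambda m}$. Using $me^{-m}\le1/e$, we conclude that
$$|w-e^{-m/2}|\le\theta\sqrt{\Lambda me^{-m}}+O(\theta^2)\le\theta\sqrt{1-\delta}+O(\theta^2)\le\theta$$
when $\theta$ is small enough. Since $e^{-m/2}\in[0,1]$, this completes the induction. ∎
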